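\documentclass{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\wt}{wt}

\title{Non-vanishing of multizeta values over function fields}
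\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a global function field and let $A\subset K$ be the ring of functions regular away from a place $\infty$. Thakur's multizeta values of $A$ are characteristic $p$ counterparts of the multiple zeta values of Euler. We prove that they never vanish, and that they are all transcendental over $K$. No condition is placed on the genus, the constant field, or the degree of $\infty$. For the polynomial ring these statements are theorems of Thakur and Chang. Earlier work on non-vanishing in higher genus requires $\infty$ to be a rational point with a special Weierstrass gap sequence. Our main tool is that a relation among the multizeta values of one ideal of $A$ holds for every ideal.
\end{abstract}

\tableofcontents

\section{Introduction}

A multiple zeta value $\sum_{n_1>\dots>n_r>0} n_1^{-s_1}\cdots n_r^{-s_r}$ is nonzero because its terms are positive. Thakur introduced analogous sums for every global function field \cite[\S 5.10]{Tha04}. In characteristic $p$ there is no positivity to appeal to, and the first thing one must ask about such a sum is whether it vanishes. This article answers that question.

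Throughout, $X$ is a smooth, projective, geometrically connected curve of genus $g$ over a finite field $\F_q$ of characteristic $p$, and $K$ is its function field. We fix a closed point $\infty$ of degree $d$ and put $A=H^0(X-\infty,\cO_X)$. We write $K_\infty$ for the completion of $K$ at $\infty$ and $\F_\infty\subset K_\infty$ for its field of constants. The normalized valuation of $K_\infty$ is $v$, and $|f|=q^{-d\,v(f)}$.

\subsection{Background on multizeta values}

\subsubsection{Definitions}

Fix a \emph{sign function}, that is, a homomorphism $\sgn:K_\infty^\times\to\F_\infty^\times$ which is the identity on $\F_\infty^\times$. Elements of sign $1$ are called \emph{monic}. An \emph{index} is a tuple $\bs=(s_1,\dots,s_r)$ of positive integers with $r\geq 1$. Its \emph{weight} is $\wt(\bs)=s_1+\dots+s_r$. By an \emph{ideal} we mean a nonzero fractional ideal of $A$.

\begin{definition}
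The \emph{multizeta value} of an ideal $\fa$ at an index $\bs$ is
\[
\zeta_\fa(\bs)=\sum_{\substack{a_1,\dots,a_r\in\fa\text{ monic}\\ |a_1|>\dots>|a_r|}}\frac{1}{a_1^{s_1}\cdots a_r^{s_r}}\in K_\infty .
\]
\end{definition}

The series converges because $\fa$ is discrete in $K_\infty$. Thakur's values are the $\zeta_A(\bs)$.

\subsubsection{Earlier work}

\paragraph{The affine line}
For $A=\F_q[\theta]$, Thakur \cite{Tha09} proved that $\zeta_A(\bs)\neq0$. He grouped the terms by degree and showed that one group dominates the others. The valuations of the groups come from a combinatorial theorem of Sheats \cite{She98}, who used it to prove the Riemann hypothesis for the Goss zeta function of $\F_q[\theta]$. Chang \cite{Cha14} then showed that relations among multizeta values are homogeneous in the weight. Together with non-vanishing, this gives transcendence, which for $r=1$ had been proved by Yu \cite{Yu91}. Chang's proof uses the $t$-motives of Anderson and Thakur \cite{AT09} and the criterion of Anderson, Brownawell and Papanikolas \cite{ABP04}.

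\paragraph{Higher genus}
Suppose that $d=1$. Matsuzuki \cite{Mat24} carried Thakur's argument over to two families of Weierstrass gap sequences at $\infty$. Sahoo and Samanta \cite{SS26} treat curves for which the differences between consecutive non-gaps are non-increasing. Some restriction is inherent in this method: when $q$ is not prime, the two largest terms in the expansion of a power sum can cancel. Remark \ref{r:tie} gives an example, along with a caution about the form of Sheats's theorem used in \cite{SS26}. We know of no general non-vanishing result for $d>1$.

\subsection{Main results}

\subsubsection{Non-vanishing}

\begin{theorem}\label{t:main}
For every curve $X$, every closed point $\infty$, every sign function, every ideal $\fa$ and every index $\bs$, we have $\zeta_\fa(\bs)\neq0$.
\end{theorem}

\subsubsection{Relations and transcendence}

Our proof of Theorem \ref{t:main} uses other ideals even when $\fa=A$. The next theorem lets us pass between them. Let $K[T_\bs]$ be the polynomial ring with one variable for each index, graded so that $T_\bs$ has weight $\wt(\bs)$. For $R\in K[T_\bs]$, let $R(\zeta_\fa)$ be the result of substituting $\zeta_\fa(\bs)$ for each $T_\bs$.

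\begin{theorem}\label{t:transfer}
Let $R\in K[T_\bs]$ have homogeneous components $R_w$. If $R(\zeta_\fa)=0$ for one ideal $\fa$, then $R_w(\zeta_\fb)=0$ for every $w$ and every ideal $\fb$.
\end{theorem}

For $A=\F_q[\theta]$ all ideals are principal, and Theorem \ref{t:transfer} is contained in Chang's theorem.

\begin{corollary}
Every $\zeta_\fa(\bs)$ is transcendental over $K$.
\end{corollary}

\begin{proof}
Suppose that $\zeta_\fa(\bs)$ is a root of a monic polynomial of degree $n$ over $K$. The component of top weight gives $\zeta_\fa(\bs)^n=0$ by Theorem \ref{t:transfer}. This contradicts Theorem \ref{t:main}.
\end{proof}

\subsection{Outline and summary}

\subsubsection{Summary of the proof}

We truncate the series to a Riemann--Roch space $L(D)$ and study the result as a function $Z_\bs(D)$ of the divisor $D$. The value $\zeta_\fa(\bs)$ is the limit of $Z_\bs$ along a sequence $D+n\infty$, which we call a ray.

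The first observation is that an exact identity among truncations spreads from one ray to all divisors. Indeed, at a prime $P$ of large degree the leading polar coefficient of $Z_\bs(D)$ is that of $Z_\bs(D-P)$, and $P$ can be chosen in any divisor class.

Next we show that the truncations satisfy linear recurrences along rays, with coefficients in a rational function field $K(\Theta)$. The reason is that ratios of power sums are values of rational functions on a single curve $Y$, a form of the ray class cover of $X$. An argument in the style of Mahler's method \cite{Nis96} then expresses the vanishing of a limit as a condition on the recurrence alone. This is related in spirit to \cite{ABP04}, but needs only linear algebra and the product formula. The condition does not mention the ray, and Theorem \ref{t:transfer} follows.

It remains to prove non-vanishing for one ideal. When $d=1$ and $q$ is not prime, we use a non-special divisor of degree $g-1$. The pole orders of the associated ideal have no gaps, so Sheats's theorem applies. Prime $q$, and genus one over $\F_4$, are handled directly. When $d>1$ no digit combinatorics is needed. A zero would force some $Z_k$ of depth one to have a closed form on $Y$, and the ramification of $Y$ above $\infty$ rules this out.

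\subsubsection{Outline of article}

In \S\ref{s:trunc} we study the ring generated by the truncations. In \S\ref{s:cover} we construct $Y$. Theorem \ref{t:transfer} is proved in \S\ref{s:transfer}. Theorem \ref{t:main} is proved in \S\ref{s:rational} for $d=1$ and in \S\ref{s:general} for $d>1$.

\section{Truncated multizeta values}\label{s:trunc}

\subsection{Basic definitions}

Fix a nonconstant $x\in A$ and a monic $u\in K$ with $v(u)=1$. For a divisor $D$ on $X$ let $L(D)=H^0(X,\cO(D))\subset K$, and define
\[
Z_\bs(D)=\sum_{\substack{a_1,\dots,a_r\in L(D)\text{ monic}\\ |a_1|>\dots>|a_r|}}\frac{1}{a_1^{s_1}\cdots a_r^{s_r}},
\qquad
S_k(D)=\sum_{\substack{a\in L(D+\infty)\smallsetminus L(D)\\ a\text{ monic}}}\frac1{a^k}.
\]
We put $Z_\emptyset=1$ and $\sigma=S_1$. If $\bs'=(s_2,\dots,s_r)$, then
\begin{equation}\label{eq:recursion}
Z_\bs(D+\infty)=Z_\bs(D)+S_{s_1}(D)\,Z_{\bs'}(D).
\end{equation}
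We regard these as $K$-valued functions on the divisors of non-negative degree. One more such function is
\[
\Theta(D)=x^{q^{\deg D+2}}.
\]

\begin{definition}
Let $\cB_w$ be the $K[\Theta]$-module spanned by the functions
\[
D\longmapsto Z_{\bs_1}(D+E_1)\cdots Z_{\bs_m}(D+E_m),
\]
where the $E_j$ are arbitrary divisors and $\sum\wt(\bs_j)=w$. Let $\cB=\sum_{w\geq0}\cB_w$.
\end{definition}

Thus $\cB$ is a ring and $S_k\in\cB_k$. If $\deg E\geq0$, then translation by $E$ preserves each $\cB_w$. We write $\varphi$ for translation by $\infty$, so that $(\varphi F)(D)=F(D+\infty)$. Since $L(D-\dv\alpha)=\alpha L(D)$, we have
\begin{equation}\label{eq:homogeneous}
F(D-\dv\alpha)=\alpha^{-w}F(D)\qquad\text{for $F\in\cB_w$ and monic $\alpha\in K$.}
\end{equation}

\begin{definition}
A \emph{ray} is a sequence $D_n=D_0+n\infty$, $n\geq 0$, with $\deg D_0\geq0$. Its ideal is $\fa=\bigcup_nL(D_n)$.
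\end{definition}

Every ideal comes from a ray, and $\zeta_\fa(\bs)=\lim_nZ_\bs(D_n)$.

\subsection{An identity principle}

Call two divisors \emph{narrowly equivalent} if they differ by the divisor of a monic element. Using $u$ to move divisors off $\infty$, we see that the narrow classes form the ray class group of conductor $\infty$. So there are finitely many classes of each degree. By the Chebotarev density theorem, every class of sufficiently large degree contains a closed point \cite[Chapter 9]{Ros02}.

\begin{proposition}\label{p:identity}
Let $F=F_0+\dots+F_w$ with $F_i\in\cB_i$. If $F$ vanishes at infinitely many members of one ray, then every $F_i$ is identically zero.
\end{proposition}

\begin{proof}
By induction it suffices to show that $F_w(D')=0$ for each $D'$ with $\deg D'\geq0$. Fix an expression for each $F_i$. These involve finitely many coefficients in $K$ and finitely many divisors $E$.

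Let $D$ be a member of the ray, of large degree, with $F(D)=0$. Choose a closed point $P$ and a monic $\alpha$ with
\[
P=D-D'+\dv\alpha .
\]
Since $\deg P$ is large, we may assume that $P\ne\infty$, that $P$ is outside the supports of $D$, $D'$ and all the $E$, that the coefficients are integral at $P$, and that the nonzero elements of the finite sets $L(D'+E)$ are units at $P$. In particular $\ord_P\alpha=1$.

Let $a\in L(D+E)$ be nonzero. If $a$ is a unit at $P$, then $\alpha/a\equiv0 \bmod P$. Otherwise $a$ lies in $L(D+E-P)=\alpha L(D'+E)$, and $\alpha/a$ is a unit at $P$. Multiplication by $\alpha$ preserves signs and the ordering by absolute value. Therefore
\[
\alpha^{\wt(\bs)}Z_\bs(D+E)\equiv Z_\bs(D'+E)\pmod P .
\]
We also have $\Theta(D)=\Theta(D')^{q^{\deg P}}\equiv\Theta(D')$. Hence $\alpha^iF_i(D)\equiv F_i(D')$ for each $i$, and
\[
0=\alpha^wF(D)\equiv F_w(D')\pmod P .
\]
So $F_w(D')\in K$ vanishes at points of arbitrarily large degree, and it must be zero.
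\end{proof}

\begin{corollary}\label{c:domain}
The ring $\cB=\bigoplus_w\cB_w$ is a graded domain. A nonzero $F\in\cB_w$ satisfies $F(D)\ne0$ for all $D$ of sufficiently large degree.
\end{corollary}

\begin{proof}
The sum is direct by Proposition \ref{p:identity}. If $FG=0$, then one factor vanishes infinitely often on a given ray, so it is zero. The last claim follows from \eqref{eq:homogeneous}, because finitely many rays meet all narrow classes of non-negative degree.
\end{proof}

Let $\cK$ be the fraction field of $\cB$. Let $\cK_w\subset\cK$ consist of the quotients $F/G$ with $F\in\cB_{w+e}$ and $0\neq G\in\cB_e$ for some $e$. The sum of the $\cK_w$ is direct. An element of $\cK_w$ can be evaluated at every divisor of sufficiently large degree. Translations are injective on $\cB$ by Proposition \ref{p:identity}, so they extend to $\cK$.

\subsection{Upper and lower bounds}

Fix a ray $(D_n)$ and put $\vartheta_n=|\Theta(D_n)|$. Then $\log\vartheta_n$ is a positive constant times $q^{\deg D_n}$, and $\vartheta_{n+1}=\vartheta_n^{q^d}$. Each sequence $Z_\bs(D_n+E)$ is bounded. So along the ray, each element of $\cB$ is bounded by a power of $\vartheta_n$.

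\begin{lemma}\label{l:upper}
There is a $c>0$ such that for every $F\in K[Z_\bs]$, the ring generated over $K$ by all the $Z_\bs$, we have
\[
\bigl|F(D_n)-\lim_mF(D_m)\bigr|=O(\vartheta_n^{-c}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:recursion} it suffices to show that $|S_k(D_n)|=O(\vartheta_n^{-c})$. Let $W=L(D_n)$. For large $n$ we have $\#W=q^{\deg D_n+1-g}$, and $S_k(D_n)$ is a sum over a coset $\xi+W$ with $|\xi|\geq1$. The polynomial $\prod_{a\in W}(T-a)$ is additive, so its derivative is constant. Expanding its logarithmic derivative in $1/T$ gives $\sum_{a\in W}a^m=0$ for $0\leq m<\#W-1$. Hence
\[
|S_k(D_n)|=\Bigl|\xi^{-k}\sum_{m\geq0}\binom{-k}{m}\sum_{a\in W}(a/\xi)^m\Bigr|\leq q^{-d(\#W-1)}. \qedhere
\]
\end{proof}

\begin{lemma}\label{l:lower}
Let $G_1,\dots,G_J\in\cK$. There is a $C>0$ such that $|G_j(D_n)|\leq\vartheta_n^{C}$ for large $n$, and such that each nonzero $G\in\sum_jK[\Theta]G_j$ satisfies
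\[
|G(D_n)|\geq\vartheta_n^{-C}\qquad\text{for all $n$ large in terms of $G$.}
\]
\end{lemma}

\begin{proof}
First let the $G_j$ lie in $\cB_0+\dots+\cB_w$. Only the lower bound needs proof. Choose a divisor $E^*$ dominating all the $E$ that occur in the $G_j$, and put $N=\deg(D_n+E^*)$. For nonzero $a\in L(D_n+E^*)$, the divisor $\dv a+D_n+E^*$ is effective of degree $N$. It is therefore at most
\[
\Lambda_N=\sum_P\lfloor N/\deg P\rfloor\,P,\qquad\text{where}\quad\deg\Lambda_N=O\Bigl(\sum_{j\leq N}q^jN/j\Bigr)=O(q^N).
\]
So the poles of $G(D_n)$ away from $\infty$ are bounded by $w\Lambda_N$ plus a divisor independent of $n$. By Proposition \ref{p:identity}, $G(D_n)\neq0$ for large $n$. The product formula gives
\[
\log_q|G(D_n)|\geq-w\deg\Lambda_N-O_G(1),
\]
as required. In general, choose a common denominator $H\in\cB$ and apply this case to $H,HG_1,\dots,HG_J$.
\end{proof}

\section{Power sums and the ray class cover}\label{s:cover}

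We now show that ratios of power sums are algebraic over $K(\Theta)$. The construction is a variant of Drinfeld's rank one shtukas. Their use in the study of power sums goes back to Thakur \cite{Tha93} and Anderson \cite{And94}.

\subsection{The curve \texorpdfstring{$Y$}{Y}}

For an $\F_q$-scheme $T$, a \emph{rigidified bundle} is a line bundle $\cL$ on $X\times T$ together with a trivialization $\iota$ along $\infty\times T$. Rigidified bundles have no nontrivial automorphisms. They have a fine moduli space $\coprod_n\mathcal J^n$, where $n$ is the degree, and $\mathcal J^0$ is the generalized Jacobian with modulus $\infty$ \cite[\S\S 8.1, 9.2]{BLR90}.

We rigidify $\Omega_X$ by $du$. For a divisor $E$ on $X$ we rigidify $\cO(E)$ by $u^{-\ord_\infty E}$, and for a $T$-point $P$ of $X-\infty$ we rigidify $\cO(P)$ by $1$. A superscript $(i)$ denotes pullback of a point, bundle or section by the $q^i$-power Frobenius of $T$. The Frobenius endomorphism of $\mathcal J^n$ is then $\cL\mapsto\cL^{(1)}$. Let $\Xi\in X(K)$ be the generic point, so that $a(\Xi^{(i)})=a^{q^i}$ for $a\in K$.

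\begin{definition}
Let $Y\subset(X-\infty)_K\times_K\mathcal J^g_K$ be the scheme of pairs $(P,\cL)$ with $\cL^{(1)}\cong\cL(P-\Xi)$ as rigidified bundles.
\end{definition}

Thus $Y\to(X-\infty)_K$ is a pullback of the Lang map. Over $\overline K$, Lang's theorem absorbs the constant $\Xi$ and identifies $Y$ with the geometric ray class cover of conductor $\infty$. We use the following facts of class field theory \cite[Chapter VI]{Ser88}.

\begin{proposition}\label{p:cft}
The curve $Y$ is geometrically connected, and is a finite \'etale Galois cover of $(X-\infty)_K$ with group $\mathcal J^0(\F_q)$. The inertia group at each geometric point above $\infty$ is
\[
\ker\bigl(\mathcal J^0(\F_q)\to\Pic^0(X)\bigr)\cong\F_\infty^\times/\F_q^\times .
\]
\end{proposition}

The cover is tame, so $Y$ has a smooth projective model $\overline Y$ over $K$.

Let $D$ be a divisor on $X$ with $\deg D\geq2g$, and let $N=\dim L(D)=\deg D+1-g$. We define
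\[
\cL_D=\Omega_{X_K}\bigl(-D+\Xi+\Xi^{(1)}+\dots+\Xi^{(N)}\bigr),\qquad z_D=\bigl(\Xi^{(N+1)},\cL_D\bigr).
\]
The bundle $\cL_D$ has degree $g$, and $z_D\in Y(K)$. Divisors of different degrees give different points.

Two translations of $D$ are induced by nonconstant $K$-morphisms $Y\to Y$. First, $z_{D+\infty}=\varphi_Y(z_D)$, where
\[
\varphi_Y(P,\cL)=\bigl(P^{(d)},\ \cL(-\infty+P+P^{(1)}+\dots+P^{(d-1)})\bigr).
\]
Second, let $\alpha\in K^\times$ have $v(\alpha)=0$. Then $z_{D+\dv\alpha}=\gamma_Y(z_D)$, where $\gamma_Y$ is the tensor product with the rigidified bundle $\cO(-\dv\alpha)$. The underlying bundle is trivial, so $\gamma_Y$ lies in the inertia group of Proposition \ref{p:cft}. We write $\gamma$ for translation by $\dv\alpha$ on $\cK$.

\subsection{Power sums as residues}

For $\varepsilon\in\F_\infty$ and a section $\omega$ of a rigidified bundle on $X\times T$, put
\[
\lambda_\varepsilon(\omega)=-\Tr_{\F_\infty\otimes\cO_T/\cO_T}\bigl(\varepsilon\cdot\iota(\omega)\bigr).
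\]

\begin{lemma}\label{l:residues}
We have $H^1(\cL_D)=0$, and $H^0(\cL_D)$ is spanned by a unique $\omega_D$ with $\lambda_1(\omega_D)=1$. Let $r_i$ be the residue of $\omega_D$ at $\Xi^{(i)}$. Then $r_0\neq0$ and
\begin{equation}\label{eq:generating}
\sum_{k\geq1}S_k(D)\,T^{k-1}=\frac{r_0}{1-\sum_{i=0}^Nr_iT^{q^i}} .
\end{equation}
For $\varepsilon\in\F_\infty^\times$ we have $\lambda_\varepsilon(\omega_D)\neq0$, and the sum of $1/a$ over the $a\in L(D+\infty)\smallsetminus L(D)$ of sign $\varepsilon$ is $r_0/\lambda_\varepsilon(\omega_D)$. In particular $\sigma(D)=r_0$.
\end{lemma}

\begin{proof}
Let $\omega$ be a nonzero section, with residues $r_i$, and put $e(T)=\sum r_iT^{q^i}$. We have $e\neq0$, since $\Omega(-D)$ has no sections. Apply the residue theorem to $a\omega$ for $a\in L(D+\infty)$. It gives $e(a)=0$ if $a\in L(D)$, and $e(a)=\lambda_{\sgn a}(\omega)$ otherwise. By Riemann--Roch, every sign occurs here.

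Since $\deg e\leq q^N=\#L(D)$, the roots of $e$ are exactly the elements of $L(D)$, and they are simple. Hence $r_0\neq0$, and $\lambda_\varepsilon(\omega)\neq0$ for $\varepsilon\neq0$. In particular $\lambda_1$ is injective on $H^0(\cL_D)$. As $\chi(\cL_D)=1$, the first claim follows.

Now take $\omega=\omega_D$. The roots of $\lambda_\varepsilon(\omega_D)-e(T)$ are the $q^N$ elements of sign $\varepsilon$ in $L(D+\infty)\smallsetminus L(D)$. Taking the logarithmic derivative and summing over these elements, we get
\[
\sum_a\frac1{a-T}=\frac{r_0}{\lambda_\varepsilon(\omega_D)-e(T)} .
\]
The remaining claims are the cases $\varepsilon=1$ and $T=0$.
\end{proof}

\subsection{Algebraicity}

\begin{definition}
Let $\cF$ be the set of $F\in\cK_0$ for which there is an $\widetilde F\in K(Y)$ with $F(D)=\widetilde F(z_D)$ for all $D$ of sufficiently large degree.
\end{definition}

The function $\widetilde F$ is unique. By Corollary \ref{c:domain} it is nonzero when $F$ is. So $\cF$ is a field, and $F\mapsto\widetilde F$ embeds it in $K(Y)$. It is stable under $\varphi$ and $\gamma$, which correspond to $\varphi_Y^*$ and $\gamma_Y^*$. It contains $\Theta$, which corresponds to the nonconstant function $(P,\cL)\mapsto x(P)^{q^g}$. Hence
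\begin{equation}\label{eq:finite}
[\cF:K(\Theta)]<\infty .
\end{equation}

\begin{proposition}\label{p:algebraic}
The field $\cF$ contains $\varphi\sigma/\sigma$, $\gamma\sigma/\sigma$, and $S_k/\sigma^k$ for every $k\geq1$.
\end{proposition}

\begin{proof}
Let $(P,\cL)$ be the universal pair over $Y$. By Lemma \ref{l:residues} and cohomology and base change, there is an open $U\subset Y$ containing every $z_D$, and a section $\omega$ of $\cL$ on $X\times U$, with $\lambda_1(\omega)=1$. Its fibre at $z_D$ is $\omega_D$.

Let $\varepsilon=\sgn\alpha$. Multiplication by $\alpha$ carries the monic elements of $L(D+\dv\alpha)$ onto the elements of sign $\varepsilon$ in $L(D)$, and likewise for $D+\infty$. So Lemma \ref{l:residues} gives $\sigma(D+\dv\alpha)/\sigma(D)=\alpha/\lambda_\varepsilon(\omega_D)$. This is the value of $\alpha/\lambda_\varepsilon(\omega)\in K(Y)$ at $z_D$.

For the other two functions we use the isomorphisms of rigidified bundles
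\[
\varphi_Y^*\cL\cong\cL\Bigl(-\infty+\sum_{0\le j<d}P^{(j)}\Bigr),\qquad
\cL^{(i)}\cong\cL\Bigl(\sum_{0\le j<i}\bigl(P^{(j)}-\Xi^{(j)}\bigr)\Bigr).
\]
They make $\varphi_Y^*\omega/\omega$ and $\omega/\omega^{(i)}$ into rational functions on $X\times Y$. Such isomorphisms are unique. Over $z_D$ they are therefore the evident equalities of sheaves of rational differentials.

Since $r_0\neq0$, the section $\omega$ generates $\cL$ at the point $(\Xi,z_D)$. This point lies on none of the divisors in the first isomorphism. So $\varphi_Y^*\omega/\omega$ is regular there. Its value is the quotient of the residues of $\omega_{D+\infty}$ and $\omega_D$ at $\Xi$, which is $\sigma(D+\infty)/\sigma(D)$. Restricting to the curve $\{\Xi\}\times Y$ shows that $\varphi\sigma/\sigma\in\cF$.

Finally, fix $i\geq1$ and suppose that $N\geq i$. The point $(\Xi^{(i)},z_D)$ lies on none of the divisors in the second isomorphism. The differential $\omega_D^{(i)}$ has residue $r_0^{q^i}\neq0$ at $\Xi^{(i)}$. So $\omega/\omega^{(i)}$ is regular at this point, with value $r_i/r_0^{q^i}$. Restricting to $\{\Xi^{(i)}\}\times Y$, we see that $r_i/r_0^{q^i}$ is the value at $z_D$ of a fixed element of $K(Y)$. Replacing $T$ by $T/r_0$ in \eqref{eq:generating} writes $S_k(D)/\sigma(D)^k$ as a fixed polynomial in finitely many of these quotients.
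\end{proof}

A \emph{tail} of $\bs$ is a tuple $(s_{j+1},\dots,s_r)$ with $0\leq j\leq r$.

\begin{corollary}\label{c:recurrence}
Let $F\in K[Z_\bs]$ be homogeneous of weight $w$. Then the $\varphi^MF$, $M\geq0$, span a finite-dimensional $K(\Theta)$-subspace of $\cK_w$.
\end{corollary}

\begin{proof}
Consider the monomials of weight $w$ in $\sigma$ and the $Z_{\mathbf t}$, where $\mathbf t$ runs over the tails of the indices occurring in $F$. There are finitely many. Their $\cF$-span is stable under $\varphi$, by \eqref{eq:recursion} and Proposition \ref{p:algebraic}. Now use \eqref{eq:finite}.
\end{proof}

\section{Changing the ideal}\label{s:transfer}

\subsection{A criterion for vanishing}

The degree of an element of $K(\Theta)$ is the degree of its numerator minus that of its denominator, with $\deg0=-\infty$.

\begin{proposition}\label{p:criterion}
Let $F\in K[Z_\bs]$. Suppose that $G_1,\dots,G_J\in\cK$ are linearly independent over $K(\Theta)$, and that for every $M\geq0$ we have
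\[
\varphi^MF=\sum_{j=1}^Jt_{j,M}\,G_j,\qquad t_{j,M}\in K(\Theta).
\]
Then for any ray $(D_n)$ the following are equivalent:
\begin{enumerate}
\item $\lim_nF(D_n)=0$.
\item For every $j$, $\deg t_{j,M}\to-\infty$ as $M\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c$ and $C$ be as in Lemmas \ref{l:upper} and \ref{l:lower}. Along the ray, a rational function $t\in K(\Theta)$ is $O(\vartheta_n^{\deg t})$.

Assume (2), and fix $M$ with $\deg t_{j,M}<-C$ for all $j$. Then $F(D_{n+M})=(\varphi^MF)(D_n)$ tends to $0$.

Assume (1). Let $B>2C$ be an integer, and let $M$ be any integer with $cq^{dM}>JB+C$. We will show that $\deg t_{j,M}<-B$. Expand the $t_{j,M}$ in $K(\!(1/\Theta)\!)$. For $Q\in K[\Theta]$, the vanishing of the coefficients of $\Theta^{-1},\dots,\Theta^{-B}$ in every $Qt_{j,M}$ amounts to $JB$ linear conditions. So there are a nonzero $Q$ of degree at most $JB$, and $p_j\in K[\Theta]$, with
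\[
\deg(Qt_{j,M}-p_j)<-B\qquad(1\leq j\leq J).
\]
Put
\[
G=\sum_jp_jG_j=Q\,\varphi^MF-\sum_j(Qt_{j,M}-p_j)G_j .
\]
By (1) and Lemma \ref{l:upper}, we have $|F(D_{n+M})|=O(\vartheta_n^{-cq^{dM}})$. Hence, as $n\to\infty$,
\[
|G(D_n)|=O\bigl(\vartheta_n^{JB-cq^{dM}}\bigr)+O\bigl(\vartheta_n^{C-B}\bigr)=o\bigl(\vartheta_n^{-C}\bigr).
\]
Lemma \ref{l:lower} forces $G=0$. The $G_j$ are independent, so every $p_j$ is zero. Therefore $\deg t_{j,M}\leq\deg(Qt_{j,M})<-B$.
\end{proof}

\subsection{Proof of Theorem \ref{t:transfer}}

Let $F$ and $F_w$ be obtained from $R$ and $R_w$ by substituting $Z_\bs$ for $T_\bs$. By Corollary \ref{c:recurrence}, for each $w$ we can choose a finite basis of the $K(\Theta)$-span of the $\varphi^MF_w$. The sum of the $\cK_w$ is direct, so the union of these bases is linearly independent. The coordinates of $\varphi^MF$ in this union are those of the various $\varphi^MF_w$.

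By hypothesis $F$ tends to $0$ along a ray with ideal $\fa$. So condition (2) of Proposition \ref{p:criterion} holds for $F$, and hence for each $F_w$. Apply the proposition to $F_w$ and a ray with ideal $\fb$. This gives $R_w(\zeta_\fb)=0$. \qed

\section{Curves with \texorpdfstring{$\infty$}{infinity} rational}\label{s:rational}

In this section $d=1$. By Theorem \ref{t:transfer}, it suffices to prove Theorem \ref{t:main} for one ideal of our choice.

\subsection{Chains of digits}

Let $e_0<e_1<\cdots$ be the values of $-v$ on the nonzero elements of an ideal $\fa$. We call $\Delta_h=e_h-e_{h-1}$, $h\geq1$, the \emph{jumps} of $\fa$. For $y,y'\in\Z_p$, write $y\preceq y'$ if each base $p$ digit of $y$ is at most the corresponding digit of $y'$. Write $y\prec y'$ if also $y\neq y'$.

\begin{definition}
Let $k\geq1$. A \emph{$k$-chain of length $n$} is a sequence of non-negative integers divisible by $q-1$ with
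\[
0=N_0\prec N_1\prec\dots\prec N_n\preceq-k .
\]
Its \emph{cost} is $\sum_{h=1}^n\Delta_hN_h$. We say that $\fa$ is \emph{good} if for all $k$ and $n$ there is a unique $k$-chain of length $n$ of least cost.
\end{definition}

Chains of every length exist, because almost all digits of $-k$ equal $p-1$. The next lemma is Thakur's argument \cite{Tha09}, in the setting of \cite{Mat24}.

\begin{lemma}\label{l:good}
If $\fa$ is good, then $\zeta_\fa(\bs)\neq0$ for every index $\bs$.
\end{lemma}

\begin{proof}
Choose monic $\xi_n\in\fa$ with $v(\xi_n)=-e_n$. The sum of $a^{-k}$ over the monic $a\in\fa$ of valuation $-e_n$ is
\[
P_n(k)=\xi_n^{-k}\sum_{c_0,\dots,c_{n-1}\in\F_q}\Bigl(1+\sum_{i<n}c_i\,\xi_i/\xi_n\Bigr)^{-k}.
\]
Expand this in monomials $\prod_i(\xi_i/\xi_n)^{m_i}$, and put $N_h=m_0+\dots+m_{h-1}$. The sum over $c_i$ vanishes unless $m_i$ is a positive multiple of $q-1$. With Lucas's theorem, this shows that the coefficient of the monomial is nonzero exactly when $(N_h)$ is a $k$-chain. The monomial has valuation
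\[
\sum_{i<n}m_i(e_n-e_i)=\sum_{h=1}^n\Delta_hN_h .
\]
As $\fa$ is good, $v(P_n(k))$ is $ke_n$ plus the least cost of a $k$-chain of length $n$. Deleting the last term of a chain lowers its cost, so $v(P_n(k))$ is strictly increasing in $n$. Hence in
\[
\zeta_\fa(\bs)=\sum_{n_1>\dots>n_r\geq0}P_{n_1}(s_1)\cdots P_{n_r}(s_r)
\]
the term with $n_i=r-i$ has smaller valuation than every other term.
\end{proof}

\subsection{Good ideals}

\subsubsection{Prime fields}

The following observation underlies the work of Diaz-Vargas \cite{DV96}.

\begin{lemma}\label{l:prime}
If $q=p$, then every ideal is good.
\end{lemma}

\begin{proof}
List the powers of $p$ in the expansion of $-k$, with multiplicity. In any chain, the digit sum of $N_h$ is at least $h(p-1)$. So $N_h$ is at least the sum of the $h(p-1)$ smallest entries of the list. These sums themselves form a chain.
\end{proof}

\subsubsection{Ideals without gaps}

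\begin{theorem}[Sheats {\cite[Theorem 1.2]{She98}}]\label{t:sheats}
Fix positive integers $m$ and $N$. Consider the expressions $N=X_1+\dots+X_m$ in positive integers, with no carries in base $p$, such that $q-1$ divides $X_1,\dots,X_{m-1}$. If there are any, then exactly one of them maximizes $X_1+2X_2+\dots+mX_m$.
\end{theorem}

\begin{corollary}\label{c:nogaps}
An ideal whose jumps all equal $1$ is good.
\end{corollary}

\begin{proof}
Fix $k$ and $n$. Let $N$ be a truncation of the $p$-adic expansion of $-k$, long enough that $N_n\prec N$ for every chain of least cost. Put $X_h=N_h-N_{h-1}$ and $X_{n+1}=N-N_n$. This identifies the chains satisfying $N_n\prec N$ with the expressions in Theorem \ref{t:sheats} for $m=n+1$. Moreover $\sum hX_h=(n+1)N-\sum N_h$.
\end{proof}

\subsubsection{The field \texorpdfstring{$\F_4$}{F4}}

One further case is needed for genus one. The proof is an exchange argument in which a change at one term of a chain outweighs the changes at all earlier terms. Kramer-Miller and Upton use estimates of this kind in their proof of the Riemann hypothesis for $\F_q[\theta]$ \cite[\S 6]{KMU23}.

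\begin{proposition}\label{p:four}
If $q=4$, then an ideal whose jumps all lie in $\{1,2\}$ is good.
\end{proposition}

\begin{proof}
Fix $k$ and $n$. Among the powers of $2$ in the expansion of $-k$, let $a_1<a_2<\cdots$ be those congruent to $1$ modulo $3$, and let $b_1<b_2<\cdots$ be those congruent to $-1$. Then $a_{i+1}\geq4a_i$ and $b_{j+1}\geq4b_j$. The two sequences play symmetric roles below. Put
\[
C(i,j)=a_1+\dots+a_i+b_1+\dots+b_j .
\]

\emph{Step 1: reduction to paths.}
Consider a chain of least cost, and suppose that $N_h$ uses $i_h$ of the $a$'s and $j_h$ of the $b$'s. The numbers $C(i_h,j_h)\leq N_h$ also form a chain, so $N_h=C(i_h,j_h)$. We view the chain as a path in $\Z^2$ starting at the origin. Its steps are nonzero pairs $(i,j)$ of non-negative integers with $i\equiv j\bmod3$.

Every such pair dominates one of $(3,0)$, $(0,3)$, $(1,1)$. Shrinking a step, while keeping the other steps, lowers the cost. So only these three steps occur. We call them horizontal, vertical and diagonal.

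\emph{Step 2: horizontal and vertical steps do not both occur.}
Suppose they do. By symmetry, we may assume that a horizontal step starting at $(i,j)$ is followed by $l-1\geq0$ diagonal steps and then a vertical step. Replace both of these non-diagonal steps by diagonal ones.

For $0\leq t<l$, the vertex $(i+3+t,j+t)$ becomes $(i+1+t,j+1+t)$, and $C$ grows by less than $b_{j+1+t}$. The next vertex $(i+l+2,j+l+2)$ becomes $(i+l+1,j+l+1)$, and $C$ drops by more than $b_{j+l+2}$. At all later vertices $C$ drops. Since
\[
2\sum_{t<l}b_{j+1+t}\leq\tfrac83\,b_{j+l}<b_{j+l+2},
\]
the cost has decreased, a contradiction.

\emph{Step 3: comparing neighbouring endpoints.}
Call a path made of the three steps \emph{unmixed} if it does not contain both a horizontal and a vertical step. Label the endpoint of an unmixed path of length $h$ by $m$, the number of horizontal steps minus the number of vertical steps. Thus $|m|\leq h$, and for $m\geq0$ the endpoint is $(h+2m,h-m)$. Let $C_h(m)$ be the value of $C$ at the endpoint, and let $\Phi_h(m)$ be the least cost of an unmixed path of length $h$ with label $m$. Put $\tau_h(m)=C_h(m+1)-C_h(m)$.

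We claim that $\tau_h(m)$ and $\Phi_h(m+1)-\Phi_h(m)$ are nonzero and have the same sign. By symmetry we may take $0\leq m<h$. Then
\[
\tau_h(m)=a_{h+2m+1}+a_{h+2m+2}-b_{h-m}.
\]
This is nonzero, since the three terms are distinct powers of $2$.

Suppose that $\tau_h(m)<0$. Take a path realizing $\Phi_h(m)$ and make its last diagonal step horizontal. Each vertex that moves has the form $(i,h-m)$ with $i\leq h+2m$. At such a vertex $C$ changes by $a_{i+1}+a_{i+2}-b_{h-m}\leq\tau_h(m)<0$. So $\Phi_h(m+1)<\Phi_h(m)$.

Suppose that $\tau_h(m)>0$. Comparing powers of $2$ gives $a_{h+2m+2}\geq2b_{h-m}$, so $\tau_h(m)>b_{h-m}$. Take a path realizing $\Phi_h(m+1)$, and let its last horizontal step be the $h_0$-th step. Make that step diagonal. Since $\tau_t(m)>-b_{t-m}$, the cost drops by
\[
\sum_{t=h_0}^h\Delta_t\,\tau_t(m)>b_{h-m}-2\sum_{t=h_0}^{h-1}b_{t-m}\geq\tfrac13\,b_{h-m}>0 .
\]
So $\Phi_h(m)<\Phi_h(m+1)$, and the claim is proved.

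\emph{Step 4: uniqueness.}
The formula above shows that $\tau_h(m)$ is strictly increasing for $m\geq0$, and by symmetry also for $m\le -1$. Moreover
\[
\tau_h(0)-\tau_h(-1)=(a_{h+1}+a_{h+2}-b_h)+(b_{h+1}+b_{h+2}-a_h)>0 .
\]
So $\tau_h$ is strictly increasing. By Step 3, $\Phi_n$ attains its minimum at a unique label. This determines the last vertex of a chain of least cost.

Suppose the label $m$ of its $(h+1)$-st vertex is known. The label of the $h$-th vertex is either $m$ or, if $m\neq0$, the neighbour of $m$ closer to $0$. Any unmixed path of length $h$ with one of these labels extends to an unmixed path with label $m$. So when both labels are available, the chain must use the one at which $\Phi_h$ is smaller. The two values differ by Step 3. Descending induction now determines every vertex.
\end{proof}

\begin{remark}\label{r:tie}
The ring $A$ itself need not be good. Let $q=4$ and $k=75$. The powers of $2$ in the expansion of $-75$ are $1,4,16,32,128,256,\dots$. For
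\[
A=\F_4[\theta,\eta]/(\eta^{12}+\eta+\theta^{13})
\]
we have $\Delta_1=12$ and $\Delta_2=1$. Exactly two chains of length two have least cost. They are $(N_1,N_2)=(21,309)$ and $(33,165)$, both of cost $561$, and their leading terms cancel in $P_2(75)$.

The first of these is obtained by making $N_1$ as small as possible, and then $N_2$. When $\Delta_1=\Delta_2=1$ it has cost $330$, while the second has cost $198$. So the description of Sheats's optimum in \cite[Definition 3.1, Lemma 3.3]{SS26}, which is correct for prime $q$, fails for $q=4$. We use only the uniqueness in Theorem \ref{t:sheats}, and we do not rely on the results of \cite{Mat24} or \cite{SS26}.
\end{remark}

\subsection{Proof of Theorem \ref{t:main} for \texorpdfstring{$d=1$}{d=1}}

By Theorem \ref{t:transfer} and Lemma \ref{l:good}, it suffices to find one good ideal. If $q$ is prime, $A$ is good by Lemma \ref{l:prime}. If $q=4$ and $g=1$, the jumps of $A$ are $2,1,1,\dots$, so $A$ is good by Proposition \ref{p:four}.

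In the remaining cases $q\geq4$, and $X$ has a divisor $D$ of degree $g-1$ with $L(D)=0$. For $g=0$ this is clear. For $g=1$ we have $q>4$, so $\#\Pic^0(X)\geq(\sqrt q-1)^2>1$ and any nontrivial class will do. For $g\geq2$ and $q\geq4$ it is a theorem of Ballet and Le Brigand \cite{BL06}. By Riemann--Roch, $\dim L(D+n\infty)=n$ for all $n\geq0$. Hence all jumps of the ideal $\bigcup_nL(D+n\infty)$ equal $1$, and it is good by Corollary \ref{c:nogaps}. \qed

\section{Places of higher degree}\label{s:general}

We now assume that $d>1$.

\subsection{Depth one}

\begin{proposition}\label{p:depthone}
For every $k\geq1$ we have $Z_k\notin\cF\sigma^k$.
\end{proposition}

\begin{proof}
Choose $\alpha\in K^\times$ with $v(\alpha)=0$ and $\varepsilon=\sgn\alpha\notin\F_q^\times$. Let $\gamma$ be translation by $\dv\alpha$. Suppose that $Z_k\in\cF\sigma^k$. By Proposition \ref{p:algebraic}, the function
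\[
\Psi=\alpha^{-k}\,\gamma Z_k/Z_k
\]
then lies in $\cF$. We view $\widetilde\Psi$ as a morphism $\overline Y\to\mathbb P^1_K$.

For $\beta\in\F_\infty^\times$, let $\Sigma_n(\beta)$ be the sum of $a^{-k}$ over the $a\in L(n\infty)$ of sign $\beta$. The elements of $A$ with $|a|\leq1$ are those of $\F_q$. So $|\Sigma_n(1)|=1$, whereas $|\Sigma_n(\varepsilon^{\pm1})|\leq q^{-d}$. For large $n$ we get
\begin{equation}\label{eq:twovalues}
|\Psi(n\infty)|=\Bigl|\frac{\Sigma_n(\varepsilon)}{\Sigma_n(1)}\Bigr|\leq q^{-d},\qquad
|\Psi(n\infty-\dv\alpha)|=\Bigl|\frac{\Sigma_n(1)}{\Sigma_n(\varepsilon^{-1})}\Bigr|\geq q^{d}.
\end{equation}

The space $\overline Y(K_\infty)$ is compact, so a subsequence of the points $z_{n\infty}$ converges to a point $z$. The function $(P,\cL)\mapsto x(P)$ tends to infinity along this subsequence, so $z$ lies above $\infty$. By Proposition \ref{p:cft}, $\gamma_Y$ fixes $z$. Hence the points $z_{n\infty-\dv\alpha}=\gamma_Y^{-1}(z_{n\infty})$ converge to $z$ along the same subsequence. Both sequences of values in \eqref{eq:twovalues} therefore tend to $\widetilde\Psi(z)\in\mathbb P^1(K_\infty)$, which is impossible.
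\end{proof}

\begin{corollary}\label{c:nosolution}
No $G\in\cF\sigma^k$ satisfies $\varphi G-G=S_k$.
\end{corollary}

\begin{proof}
Otherwise $Z_k-G$ is fixed by $\varphi$, so along a given ray it is eventually equal to a constant $\kappa\in K$. Write $Z_k-G=F/H$ with $F\in\cB_{k+e}$ and $H\in\cB_e$. Then $F-\kappa H$ vanishes at almost all members of the ray. Since $k>0$, Proposition \ref{p:identity} gives $F=0$. So $Z_k=G$, contradicting Proposition \ref{p:depthone}.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{t:main}}

Fix $\bs=(s_1,\dots,s_r)$. For $0\leq j\leq r$ put
\[
W_j=Z_{(s_{j+1},\dots,s_r)},\qquad V_j=\sigma^{s_1+\dots+s_j}\,W_j .
\]
Thus $V_0=Z_\bs$ and $W_r=1$. By \eqref{eq:recursion}, $\varphi W_j=W_j+S_{s_{j+1}}W_{j+1}$ for $j<r$.

\begin{lemma}\label{l:independent}
The elements $V_0,\dots,V_r$ are linearly independent over $\cF$.
\end{lemma}

\begin{proof}
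Suppose not, and let $i$ be maximal such that $V_i$ lies in the $\cF$-span of $V_{i+1},\dots,V_r$. Then $i<r$, and $V_{i+1},\dots,V_r$ are independent. Write
\[
W_i=\sum_{j>i}G_jW_j,\qquad G_j\in\cF\sigma^{s_{i+1}+\dots+s_j}.
\]
Apply $\varphi$ to both sides. By Proposition \ref{p:algebraic}, each side becomes a combination of the $W_j$, $j>i$, with coefficients in the same spaces as the $G_j$. By independence we may compare the coefficients of $W_{i+1}$. This gives
\[
G_{i+1}+S_{s_{i+1}}=\varphi G_{i+1},
\]
contradicting Corollary \ref{c:nosolution}.
\end{proof}

Let $f_1=1,f_2,\dots,f_m$ be a basis of $\cF$ over $K(\Theta)$. By Lemma \ref{l:independent}, the products $f_lV_j$ are linearly independent over $K(\Theta)$. By Proposition \ref{p:algebraic} the space $\sum_{j\geq1}\cF V_j$ is stable under $\varphi$, and it contains $\varphi V_0-V_0$. Hence
\[
\varphi^MZ_\bs\in V_0+\sum_{j\geq1}\cF V_j\qquad\text{for all }M\geq0 .
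\]
So the coordinate of $\varphi^MZ_\bs$ at $f_1V_0$ is always $1$, and condition (2) of Proposition \ref{p:criterion} fails. Therefore $Z_\bs$ has a nonzero limit along every ray, which means that $\zeta_\fa(\bs)\neq0$ for every ideal $\fa$. Together with \S\ref{s:rational}, this proves Theorem \ref{t:main}. \qed

\end{document}
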